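\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,shuffle,hyperref}

\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cr}{Cor}
\DeclareMathOperator{\CoLie}{CoLie}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\lad}[1]{\langle #1\rangle}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title[The depth conjecture in even weights up to 16]{Goncharov's depth conjecture in top depth for multiple polylogarithms of even weight up to 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Goncharov's depth conjecture in weight $2k$ and depth $k$ for $k\le 8$, over any field of characteristic zero. For arbitrary $k$ we prove it modulo those values of $\Li_{k;1,\dots,1}$ in which at least three arguments equal $1$.
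\end{abstract}
\maketitle

\section{Introduction}
In \cite{Ru} Rudenko showed that every multiple polylogarithm of weight $2k$ can be written in depth at most $k$. Goncharov's depth conjecture \cite[Conjecture 7.6]{Go} predicts exactly when one can do better: the only obstruction to depth $k-1$ should be an iterated cobracket. Concretely, the function $\Li_{k;1,\dots,1}(x_1,\dots,x_k)$ should satisfy the five-term relation of the dilogarithm in each argument, modulo products and lower depth.

For $k=2$ this is a theorem of Gangl \cite{Ga}, reproved by Goncharov and Rudenko \cite{GR}. For $k=3$, Matveiakin and Rudenko \cite{MR} deduced the five-term relation from the six-fold symmetries, and Charlton \cite{Ch} then established those symmetries. An essential step in his proof is the reduction of the `Nielsen terms', in which some argument equals $1$. We know of no published proof for any $k\ge4$.

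We prove the conjecture for all $k\le8$. We do not settle it for every $k$, but most of the argument is uniform: for every $k$ we show that the conjecture holds modulo Nielsen terms, and that every Nielsen term reduces to terms with at least three arguments equal to $1$. The bound on $k$ is used only in Section~\ref{sec:three}.

Our input is Rudenko's quadrangulation formula. Isolating a single term of a polygon identity by collapsing alternate vertices is a device from \cite{CGR}, and degenerations of the quadrangular functional equation are the main tool of \cite{MR,Ch}. We use two families of degenerate polygons that can be handled for all $k$ at once. In the first, about half of the vertices alternate between $0$ and $\infty$. In the second, $\infty$ is the only value that recurs in different parts of the polygon. No computer calculation is involved.

\section{Polygons and their degenerations}\label{sec:notation}
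Let $F$ be a field of characteristic zero and $\Lc_\bullet(F)$ the Lie coalgebra of multiple polylogarithms of \cite[\S2]{MR}. Its weight $n$ part is spanned by correlators $\Cr(x_0,\dots,x_n)$, which are invariant under cyclic shifts and translations. Fix $k\ge2$, let $\Qc$ be the quotient of $\Lc_{2k}(F)$ by the elements of depth less than $k$, and put
\[ f(x_1,\dots,x_k)=\Li_{k;1,\dots,1}(x_1,\dots,x_k)\in\Qc,\qquad x_i\in F^\times .\]
Let $N_j\subset\Qc$ be spanned by the values of $f$ with at least $j$ arguments equal to $1$. We use the following known facts; see \cite[\S\S2,4]{MR}, \cite[\S2]{Ch} and \cite[Proposition 3.10]{Ru}.
\begin{itemize}
\item A correlator with $k+1$ equal entries vanishes in $\Qc$.
\item The values of $f$ span $\Qc$, and $f$ vanishes on shuffle products of non-empty words.
\item Specialization preserves depth. It takes $f(x)$ to $f(\bar x)$ if all $x_i$ are units, and to $0$ otherwise.
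\item The iterated truncated cobracket $\Qc\to\CoLie_k(\Lc_2(F))$ takes $f(x)$ to $\pm\Li_2(x_1)\otimes\dots\otimes\Li_2(x_k)$. The space $\Lc_2(F)$ is presented by the five-term relation.
\end{itemize}

\begin{Thm}\label{thm:main}
For every $k\ge2$ the kernel of $\Qc\to\CoLie_k(\Lc_2(F))$ is $N_3$. For $k\le8$ this map is an isomorphism.
\end{Thm}

Specialization preserves each $N_j$. We may therefore adjoin variables to $F$ and prove identities for \emph{generic}, that is algebraically independent, arguments.

\subsection{The quadrangulation formula}
A \emph{polygon} is a cyclic sequence of points of $\mathbb P^1(F)$, coloured alternately black and white. Take non-commuting symbols $X_x$, $x\in F$, and put $g_x=1-X_x$, $g_\infty=1$. Extend $\Cr$ linearly to power series in the $X_x$ by applying it to the part of degree $2k+1$. For a polygon $P$ put
\[ W(P)=\Cr\Big(\prod_{x\in P}g_x^{\pm1}\Big)\in\Qc, \]
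with exponent $+1$ at black vertices and $-1$ at white ones. Up to sign this is the symmetrized quadrangular polylogarithm of \cite{MR}.

A quadrangle with black vertices $b,b'$ has the \emph{label}
\[ \kappa(b,w,b',w')=\frac{(w'-b)(w-b')}{(w-b)(w'-b')}. \]
Given a dissection into even polygons, direct each edge of the dual tree away from the piece whose boundary traverses the diagonal from white to black. For a directed tree $T$ with labelled vertices, $f(T)$ is the sum of $f$ over all orderings compatible with the arrows. By the shuffle relations, reversing an arrow changes the sign of $f(T)$; see \cite{SW}.

Modulo lower depth, Rudenko's formula (\cite[Theorem 1.2]{Ru}, used in $\Lc_\bullet(F)$ in \cite{MR,Ch}) says the following. We have $W(P)=0$ if $P$ has at most $2k$ vertices. If $P$ has $2k+2$ distinct vertices, then
\begin{equation}\label{eq:quad}
W(P)=\pm\sum_{\text{quadrangulations}}f(T).
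\end{equation}
The sign depends only on $k$, and we absorb it into $W$. Vertices at $\infty$ are allowed by specialization, since a correlator containing a point that tends to $\infty$ specializes to one with only two distinct entries. In \cite{Ru} the roles of the two colours are exchanged, which is harmless by the next lemma. Its first part is the functional equation of \cite{MR}.

\begin{Lem}\label{lem:cocycle}
For any $x_0,\dots,x_{2k+2}$, giving the first vertex of each term the same colour, we have
\[ \sum_i(-1)^iW(x_0,\dots,\widehat{x_i},\dots,x_{2k+2})=0. \]
Exchanging the colours of a $(2k+2)$-gon changes the sign of $W$.
\begin{proof}
The product $(g_{x_0}-g_{x_1})(g_{x_1}^{-1}-g_{x_2}^{-1})\cdots$ has $2k+2$ factors, so it has no part of degree $2k+1$. Its expansion consists of the displayed terms and of shorter polygons. For the second claim put $x_{2k+2}=x_0$.
\end{proof}
\end{Lem}

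\subsection{Repeated vertices}
By the shuffle relations, $\Phi=\sum f(x_1,\dots,x_k)\,\xi_{x_1}\cdots\xi_{x_k}$ is a Lie element in letters $\xi_x$. (Only finitely many letters matter at any one time.) By Lazard elimination \cite{Re} it is a Lie element in the free generators $\ad(\xi_1)^n\xi_x$ with $x\ne1$. For $m+j=k$ and $x_i\neq1$, let
\[ f(x;s)=f(x_1,\dots,x_m;s_1,\dots,s_m) \]
be the homogeneous polynomial of degree $j$ whose coefficient of $\prod s_i^{n_i}$ is the coefficient of $\prod\ad(\xi_1)^{n_i}\xi_{x_i}$ in $\Phi$. Equivalently,
\begin{equation}\label{eq:gen}
\sum f(1^{n_0},x_1,1^{n_1},\dots,x_m,1^{n_m})\,t_0^{n_0}\cdots t_m^{n_m}=f(x;t_0-t_1,\dots,t_{m-1}-t_m),
\end{equation}
where $1^n$ is a string of $n$ ones. We have $f(1^k)=0$, and for $m\ge1$ the coefficients of $f(x;s)$ span $N_j/N_{j+1}$.

The shuffle relations hold in the pairs $z_i=(x_i,s_i)$. Hence $f(T;s)$ makes sense for trees, and
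\begin{equation}\label{eq:reroot}
f(z_1,\dots,z_m)=(-1)^{i-1}f\big(z_i,\,(z_{i-1},\dots,z_1)\shuffle(z_{i+1},\dots,z_m)\big).
\end{equation}
In particular, if $j\ge1$ and $f(x;s)$ is independent of $s_1$ for all generic $x$, then it vanishes. The same holds for $s_m$.

A \emph{cell} is obtained from a quadrangle with four distinct vertices by replacing each side $(a,b)$ by a path $(a,b,a,\dots,b)$ with $2n+1$ edges. We say that this side has $n\ge0$ \emph{zigzags}. Attach a variable $t$ to each of the four sides, and let the parameter $s$ of the cell be $\sum\pm t$, with $+$ for the sides running from white to black.

\begin{Prop}\label{prop:cells}
For any $(2k+2)$-gon $P$, the value $W(P)$ is the sum, over all dissections of $P$ into cells, of the coefficient of $\prod t^n$ in $f(T;s)$. The product runs over all sides of all cells. A dissection with $m$ cells contributes an element of $N_{k-m}$.
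\begin{proof}
Functions on polygons form a Lie algebra under
\[ [A,B](P)=\sum_{\text{diagonals}}\big(A(P_1)B(P_2)-B(P_1)A(P_2)\big), \]
where the diagonal cuts $P$ into even pieces $P_1\to P_2$. A Lie polynomial in such functions is evaluated by pairing it with the dual trees of dissections. Thus \eqref{eq:quad} reads $W=\Phi(H)$, where $H_x$ is the indicator function of quadrangles with label $x$.

Specialize first the coincidences among black vertices, then those among white vertices, and then the others one at a time. The formula persists, with $H_1$ the indicator function of `$b=b'$ or $w=w'$'. The indicator function of `$b=b'$' is central. Indeed, three consecutive vertices $b,w,b$ of $P$ lie in two quadrangles cut off by a diagonal, and these leave the same polygon and give opposite signs. The same applies to `$w=w'$'. So we may replace $H_1$ by minus the indicator function of the quadrangles $(b,w,b,w)$.

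Bracketing with this function adds a zigzag on an edge, with sign $+$ if the edge runs from white to black and $-$ otherwise. Along one side of a cell these signs alternate and add up to $\pm1$. Hence $\ad(H_1)^nH_x$ is supported on cells with label $x$ and has generating function $s^n$.
\end{proof}
\end{Prop}

In particular $W$ is projectively invariant, and $W(0,y_0,\infty,y_1,\dots,\infty,y_k)=f(y_1/y_0,\dots,y_k/y_{k-1})$ for white $y_i$. Exchanging the colours in this polygon gives the inversion relation
\begin{equation}\label{eq:inv}
f(x_1^{-1},\dots,x_m^{-1};s)=(-1)^kf(x_1,\dots,x_m;s).
\end{equation}

\begin{Lem}\label{lem:van}
Let $\varepsilon\in\{0,1\}^{m+1}$ have $d$ pairs of equal neighbours. If $d+2\nu<j$, then all derivatives of order $\nu$ of \eqref{eq:gen} vanish at $t=\varepsilon$.
\begin{proof}
Expanding $g_0^{-1}g_{y_0}\cdots g_{y_k}$ shows that $f(y_1/y_0,\dots,y_k/y_{k-1})=\pm\Cr(X_0^kX_{y_0}\cdots X_{y_k})$. So \eqref{eq:gen} equals $\pm\Cr\big(X_0^k\prod_iX_{y_i}(1-t_iX_{y_i})^{-1}\big)$, where $x_i=y_i/y_{i-1}$. In a Taylor coefficient at $\varepsilon$, the $i$-th factor becomes $(1-g_{y_i})^{\nu_i+1}$ or $(g_{y_i}^{-1}-1)^{\nu_i+1}$. After inserting $g_\infty$ where necessary, the product expands into alternating words of length at most $m+1+d+2\nu\le k$. Modulo $X_0^{k+1}$ we can write $\pm X_0^k$ as a product of $k$ factors $g_0^{\pm1}-g_\infty^{\pm1}$ with alternating exponents. Only polygons with at most $2k$ vertices remain.
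\end{proof}
\end{Lem}

\subsection{Ladders}
Let $w$ be an alternately coloured word with $k+1+\ell$ entries. Complete it to a $(2k+2)$-gon by a \emph{string} of vertices equal to $0$ when white and $\infty$ when black. Write $\lad w$ for the value of $W$ on this polygon. We extend this multilinearly to entries $*=(0)-(\infty)$, and write $w^{-1}$ for the image of $w$ under $y\mapsto1/y$.

\begin{Lem}\label{lem:star}
Let $\ell\in\{0,1\}$. If $w$ has $\ell+1$ entries $*$, then $\lad w=0$. If it has $\ell$ such entries, then $\lad w=(-1)^{k+\ell}\lad{w^{-1}}$.
\begin{proof}
Each $*$ contributes a factor divisible by $X_0$, so $W$ vanishes on polygons with $k+1$ of them. It also vanishes when two neighbours coincide. For the first claim replace all but one of the string vertices by $*$. For the second replace all of them, and apply $y\mapsto1/y$ to one of the two surviving terms.
\end{proof}
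\end{Lem}

From now on $y_0,\dots,y_m$ are generic, $x_i=y_i/y_{i-1}$, and $\rho(x)=1/(1-x)$. A \emph{step} is a quadrangle formed by an edge of the string and two of the points $y_i$, say $y$ followed by $y'$. If $y$ is black, its label is $\rho(y'/y)$ and we set $s=-1$. If $y$ is white, its label is $\rho^{-1}(y'/y)$ and we set $s=1$.

\begin{Lem}\label{lem:ladder}
Let $w$ arise from $(y_0,\dots,y_m)$ by inserting $d$ constants from $\{0,\infty\}$ between distinct pairs of neighbours. Complete $w$ by a string with $m-d$ edges. Then, modulo $N_{j+1}$, the value $\lad w$ is the sum of $f(T;s)$ over the quadrangulations of this polygon in which each quadrangle has distinct vertices and each string edge lies in a step. Here $s=\pm1$ on the steps as above, and $s=0$ elsewhere.
\begin{proof}
Consider a dissection of the $(2k+2)$-gon with $m'$ cells. A cell containing a string edge has a side joining two $y_i$ of opposite colours, and different cells span disjoint intervals. There are only $m-d$ changes of colour among the $y_i$. Counting string edges gives
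\begin{equation}\label{eq:count}
2k-m-d\le(m-d)+2(k-m').
\end{equation}
So $m'\le m$, and equality forces $m-d$ steps with all zigzags on the string. Summing over the distribution of the zigzags evaluates $f(T;s)$ as stated.
\end{proof}
\end{Lem}

A constant $e$ between $y_{i-1}$ and $y_i$ that is at least two changes of colour away from any other constant lies in one of three quadrangles. These are the \emph{left ear} $(y_{i-2},y_{i-1},e,y_i)$, the \emph{right ear} $(y_{i-1},e,y_i,y_{i+1})$, and the \emph{middle quadrangle} $(y_{i-1},e,y_i,c)$ with $c$ on the string, which requires $c\ne e$. When we direct all arrows towards $y_m$, a sign arises from each step or ear that begins at a white vertex and from each middle quadrangle that begins at a black one, except for the last piece.

\section{Identities modulo Nielsen terms}\label{sec:zero}
In this section we work in $\Qc/N_1$.

\begin{Prop}\label{prop:six}
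The function $f$ changes sign under $x_i\mapsto1/x_i$ and under $x_i\mapsto1-x_i$, for each $i$.
\begin{proof}
Lemma~\ref{lem:star} for $(y_0,\dots,y_k)$, together with \eqref{eq:inv} and $\rho^3=1$, gives
\begin{equation}\label{eq:rho}
f(x_1,x_2,x_3,\dots)=f(\rho x_1,\rho^{-1}x_2,\rho x_3,\dots).
\end{equation}
Let $w=(y_0,\infty,y_1,\dots,y_k)$ with $y_0$ black. Apply Lemma~\ref{lem:cocycle} to $w$ followed by a string of $k+1$ vertices ending in $0$. Omitting any $y_i$ gives an element of $N_1$, so $\lad{y_0,\dots,y_k}=(-1)^k\lad w+\lad{w^{-1}}$. With $\eta=(y_1-y_2)/(y_0-y_2)$, Lemma~\ref{lem:ladder} and \eqref{eq:inv} turn this into
\begin{align*}
f(x_1,x_2,x_3,\dots)={}&f(\eta^{-1},\rho(x_1x_2),\rho^{-1}x_3,\dots)-f(x_1^{-1},\rho x_2,\rho^{-1}x_3,\dots)\\
&+f(\eta,\rho^{-1}(x_1x_2),\rho x_3,\dots).
\end{align*}
Put $\Psi(u,v)=f(u,v,x_3,\dots)+f(u^{-1},v,x_3,\dots)$ and $(a_0,a_1,a_2,a_3)=(y_0,\,y_1-y_0,\,y_2-y_1,\,-y_2)$. By \eqref{eq:rho} the identity becomes
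\begin{equation}\label{eq:psi}
\Psi\Big({-\frac{a_1}{a_2}},-\frac{a_3}{a_0}\Big)=\sum_{i=0,1}f\Big(\frac{a_0+a_1}{a_i},\frac{-a_3}{a_0+a_1},x_3,\dots\Big).
\end{equation}
The left side is symmetric in $a_1,a_2$ and the right side in $a_0,a_1$. Hence the left side is symmetric in $a_0,a_1,a_2$, and by \eqref{eq:inv} also in $a_3,a_1,a_2$. The permutation $(a_1a_3)(a_0a_2)$ now gives $\Psi(u,v)=\Psi(v,u)$.

Restrict $\Phi$ to the words containing exactly one of $x_i^{\pm1}$ for each $i$, and let $D$ be the derivation $\xi_x\mapsto\xi_x+\xi_{1/x}$. The Dynkin--Specht--Wever identity, whose proof applies to any derivation, gives
\[ D\Phi=\sum f(u_1,\dots,u_k)\,[\dots[D\xi_{u_1},\xi_{u_2}],\dots,\xi_{u_k}]. \]
This vanishes by the symmetry of $\Psi$. But $D/2$ counts the degree in the generators $\xi_x+\xi_{1/x}$, so $\Phi$ involves only the generators $\xi_x-\xi_{1/x}$. This proves the first claim, and $\Psi=0$. Then \eqref{eq:psi} gives antisymmetry under $x_1\mapsto x_1/(x_1-1)$, and \eqref{eq:reroot} transfers it to the other arguments.
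\end{proof}
\end{Prop}

\begin{Thm}\label{thm:five}
Modulo $N_1$, the function $f$ satisfies the five-term relation in each argument.
\begin{proof}
By Proposition~\ref{prop:six} we may forget the colours in \eqref{eq:quad}. Number the vertices, read each cross-ratio in increasing order, and direct the tree towards the side joining the first and last vertices. Then $W=\pm\Phi(H)$ for the Gerstenhaber bracket of functions of tuples of points. The alternating sum in Lemma~\ref{lem:cocycle} is a derivation of this bracket \cite{Ge}. So for every $(2k+3)$-gon,
\begin{equation}\label{eq:pent}
\sum(-1)^af(T)=0.
\end{equation}
The sum runs over dissections into quadrangles and one pentagon, $a$ is the least index in the pentagon, and the pentagon is labelled by its five-term combination $V$. Pieces with a repeated vertex contribute zero.

Write $V(x,y)$ for the combination attached to $(0,\infty,1,x,xy)$. Fix generic $x_4,\dots,x_{k+1}$ and put $\Xi(x,y,z)=f(V(x,y),z,x_4,\dots,x_{k+1})$. As $V$ is alternating in the five points,
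\begin{equation}\label{eq:xi}
\Xi(y,x,z)=\Xi(x,y,z)=-\Xi(x^{-1},xy,z).
\end{equation}
For a string of $k+1$ vertices followed by $y_0,\dots,y_{k+1}$, each piece must contain one string edge, and \eqref{eq:pent} reads
\begin{equation}\label{eq:five}
\sum_{i=1}^k\pm f(x_1,\dots,V(x_i,x_{i+1}),\dots,x_{k+1})=0.
\end{equation}
The terms with $i\ge2$ are antisymmetric under $x_1\mapsto x_1^{-1}$ and $x_1\mapsto1-x_1$. So $\Xi$ has these antisymmetries in its first argument, and hence in all three.

Next take a string of $k$ vertices ending in $\infty$, followed by $y_1,\infty,b,y_2,\dots,y_{k+1}$. Exactly one piece has no string edge, and it is $(y_1,\infty,b,y_2)$ or $(y_1,\infty,b,y_2,y_3)$. Choose $b$ so that the former has label $x_1$. The dissections containing it then give the terms $i\ge2$ of \eqref{eq:five}, up to a common sign. Let $r_p$ be a cross-ratio of the four points of $\{0,\infty,y_1,y_2,y_3\}$ other than $p$. Comparing the two relations, we get
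\[ \Xi(x_1,r_0,r_{y_2})=\pm\,\Xi(x_1,r_{y_3},r_{y_1}). \]
This holds for every ordering of five generic points. Using it twice gives $\Xi(x,y,z)=\pm\Xi(x,z,y)$.

Thus $\Xi$ is preserved up to sign by a set of monomial substitutions generating $\mathrm{GL}_3(\mathbb Z)$. If $\Xi\ne0$, the signs form a character, which factors through the determinant because $\mathrm{SL}_3(\mathbb Z)$ is perfect. But $x\leftrightarrow y$ has sign $+$, while $x\mapsto x^{-1}$ has sign $-$. Hence $\Xi=0$, and \eqref{eq:reroot} deals with the other arguments.
\end{proof}
\end{Thm}

\section{Additive relations for Nielsen terms}\label{sec:add}
Fix $j\ge1$ with $m=k-j\ge1$, and work modulo $N_{j+1}$. Take generic points $p_0,\dots,p_{m+1}$ in cyclic order, coloured arbitrarily. A side whose ends have different colours is a \emph{gap}, and the gaps divide the points into \emph{arcs}. Replace $p_i$ by a \emph{block} $(p_i,\infty,p_i,\dots,p_i)$ with $n_i$ copies of $\infty$, and insert $\infty$ on each side that is not a gap. Let $W(t)=\sum W(P)\prod t_{p_i}^{n_i}$, summed over the $(2k+2)$-gons $P$ so obtained.

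\begin{Lem}\label{lem:blocks}
A polygon of this kind with fewer than $m+2$ blocks has $W\in N_{j+1}$. With $m+2$ blocks,
\[ W(t)=\sum_T\pm\prod_{pq}(t_p-t_q)\;f(T;s). \]
Here $T$ runs over the triangulations with no monochromatic triangle, and $pq$ over the monochromatic diagonals of $T$. The sign is $+$ if there are no such diagonals. A triangle $(a,p,q)$, in cyclic order, with $p,q$ white has label $(q-a)/(p-a)$ and $s=t_p-t_q$. If $p,q$ are black, the label is inverted and $s$ is negated.
\begin{proof}
A cell contains at least three of the $p_i$, and the two pieces cut out by a diagonal share at most two of them. By induction a polygon with $n$ blocks has at most $n-2$ cells. In case of equality the cells come from the quadrangles $(a,p,\infty,q)$ of a triangulation. A diagonal shared by the blocks of $p$ and $q$ joins $p$ to $q$ if their colours differ. Otherwise it joins $p$ to a copy of $\infty$ in the block of $q$, or vice versa. These two possibilities give factors $t_q$ and $t_p$ and opposite arrows. Now apply Proposition~\ref{prop:cells}.
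\end{proof}
\end{Lem}

Let $a_0,\dots,a_m$ be generic. For an ordering $(i_1,\dots,i_m,c)$ of $0,\dots,m$, put $r_0=\sum a_i$, $r_l=r_{l-1}-a_{i_l}$ and
\[ g(i_1,\dots,i_m)=f(r_1/r_0,\dots,r_m/r_{m-1};s_{i_1},\dots,s_{i_m}). \]
Take letters $a_i^{(e)}$ of \emph{degree} $e\ge0$. Let $G_c$ be the non-commutative polynomial in which $a_{i_1}^{(e_1)}\cdots a_{i_m}^{(e_m)}$ has the coefficient of $\prod s_{i_l}^{e_l}$ in $g(i_1,\dots,i_m)$. A bar denotes the anti-automorphism $a_i^{(e)}\mapsto(-1)^ea_i^{(e)}$, which corresponds to reversing words and negating the $s_i$. The free algebra acts on itself by $u\cdot v=uv+v\bar u$ for letters $u$, and hence for all Lie elements $u$. Let $\Delta$ be the coproduct dual to the shuffle product. For $r\ge2$ let $D_r$ be the derivation that acts on $a_i^{(e)}$ as $s^e\mapsto\partial^r(s^{e+1})$ acts on powers of $s$.

\begin{Prop}\label{prop:add}
We have $\sum_cG_c\cdot a_c^{(0)}=0$, and $(D_r\otimes1)\Delta G_c=0$ for all $r\ge2$. In particular
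\begin{equation}\label{eq:sing}
\sum_i\partial_{s_i}^r\big(s_if(x;s)\big)=0\qquad(r\ge2).
\end{equation}
\begin{proof}
Put $a_i=p_{i+1}-p_i$. Suppose that a white arc beginning at $p_0$, with sequence of sides $J$, is followed by the gap $c$ and a black arc ending at $p_{m+1}$, with sequence of sides $K$. The triangulations in Lemma~\ref{lem:blocks} then correspond to shuffles, and $W(t)=g(J\shuffle\bar K)$.

Apply Lemma~\ref{lem:cocycle} to the $(2k+3)$-gons made of blocks with $\infty$ inserted on every side except $p_{m+1}p_0$. Only the omission of an inserted $\infty$ contributes, always with the same sign. This is the first relation.

For the second, fix $J$ and $K$, and call the black arc $A$. A side $i\in J$ splits the white arc into $B$ followed by $C$. Apply Lemma~\ref{lem:cocycle} to the $(2k+3)$-gons with $\infty$ inserted on all sides except the three that separate $A$, $B$ and $C$. For $i<l$ in $J$, let $W_{il}$ be the function $W(t)$ with the points between the sides $i$ and $l$ recoloured black. Omitting a vertex next to the side $i$, or an inserted $\infty$ in $B$ or $C$, accounts for the displayed terms in
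\begin{equation}\label{eq:three}
s_iW=\sum_{l<i}W_{li}-\sum_{l>i}W_{il}+\cdots.
\end{equation}
Let $\partial_B=\sum_{p\in B}\partial/\partial t_p$, and define $\partial_C$ likewise. We claim that $\partial_B\partial_C$ kills the remaining terms. Those coming from an $\infty$ in $A$ have four arcs, two of which are $B$ and $C$. A monochromatic diagonal joins opposite arcs, so a triangulation cannot have such diagonals of both colours. Each of their summands is therefore killed by $\partial_B$ or by $\partial_C$. The terms coming from the side between $A$ and $B$ are killed by $\partial_C$, and those from the side between $C$ and $A$ by $\partial_B$.

Likewise, only the part $U_{il}$ of $W_{il}$ coming from triangulations with a white diagonal survives. It is invariant under shifting the middle arc, so $\partial_{s_i}U_{il}=\partial_{s_l}U_{il}$. On the surviving terms $\partial_B\partial_C=-\partial_{s_i}^2$. Apply $\partial_{s_i}^{r-2}\partial_B\partial_C$ to \eqref{eq:three} and sum over $i\in J$. The $U_{il}$ cancel, leaving $\sum_{i\in J}\partial_{s_i}^r\big(s_i\,g(J\shuffle\bar K)\big)=0$. This is the second relation, and \eqref{eq:sing} is the case of empty $K$.
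\end{proof}
\end{Prop}

\begin{Lem}\label{lem:sing}
Let $h\neq0$ be a homogeneous polynomial of degree $e$ in $n$ variables that satisfies \eqref{eq:sing}. If $n=1$ then $e=0$. If $n=2$ then $e\le1$. If $n=e=3$ then $h$ is a multiple of $(s_1-s_2)(s_1-s_3)(s_2-s_3)$.
\begin{proof}
Write $s_1\cdots s_nh=\sum\phi(b)\prod s_i^{b_i}/b_i!$. The equations become
\[ \sum_ib_i\,\phi(b_1,\dots,b_i+u,\dots,b_n)=0\qquad(b_i\ge1,\ u\ge1). \]
The case $n=1$ is clear. For $n=2$, the equations with $u=1$ determine $\phi$ from $\phi(1,e+1)$. If $e\ge2$, they give $\phi(3,e-1)=\binom e2\phi(1,e+1)$, whereas $u=2$ gives the factor $1-e$.

For $n=e=3$, let $A_i$ be the value of $\phi$ with $4$ in place $i$, let $B_{il}$ be the value with $3$ in place $i$ and $2$ in place $l$, and let $E=\phi(2,2,2)$. Then
\[ \sum_iA_i=0,\qquad\sum_lB_{li}=-2A_i,\qquad\sum_lB_{il}=-3A_i,\qquad B_{il}+B_{li}=-E/2. \]
So $5A_i=E=0$, and $B$ is antisymmetric with zero row sums.
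\end{proof}
\end{Lem}

\section{Reduction of terms with one or two arguments equal to 1}\label{sec:onetwo}
\begin{Thm}\label{thm:onetwo}
For every $k\ge2$ we have $N_1=N_2=N_3$.
\end{Thm}

Throughout this section $j\in\{1,2\}$, $m=k-j$, and we work modulo $N_{j+1}$.

\subsection{Tails}
A \emph{tail} is a word $\tau$ in generic labels. For $j=2$ one of its letters, not the first, is marked. Given a word $h$ placed in front of $\tau$, let $\gamma_i(h,\tau)$ be the coefficient in $f(h,\tau;s)$ of $s_i$ if $j=1$, and of $s_is_b$ if $j=2$, where $b$ is the position of the mark. We extend this linearly in $\tau$ and put
\[ \alpha=\gamma_1,\qquad\beta=\gamma_2-\gamma_1. \]

Our ladders will end in a word $\mathbf t=(y_a,\dots,y_m)$ with $j-1$ constants inserted, none of them directly after $y_a$. Root the trees belonging to $\mathbf t$ at its first step and expand them. This gives a signed sum of words $v$, each with a sequence $\sigma$ of parameters $s$. For $j=1$ there is a single word, and we put $\tau(\mathbf t)=\pm v$. For $j=2$ each $\sigma$ has one zero. Let $\sigma'$ be the alternating sequence of signs with the same first entry as $\sigma$, and put
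\[ \tau(\mathbf t)=\sum\pm\sum_b(\sigma_b-\sigma'_b)\,(v\text{ marked at }b). \]

For either colour of $y_a$, \emph{the $\tau(\mathbf t)$ span all tails}. For $j=2$, put the constant between $y_{b-1}$ and $y_b$, and choose it so that the middle quadrangle is excluded. Exactly one word, coming from the left ear, then has its zero at $b$. Its labels are birational coordinates, and all other words have their zero later. The claim follows by descending induction on $b$.

Now put
\[ \Lambda(h;s)=\sum\pm\big(f(h,v;s,\sigma)-f(h,v;s,\sigma')\big), \]
omitting the second term for $j=1$. This is an affine function of $s$ with gradient $\gamma_i(h,\tau(\mathbf t))$. By Lemma~\ref{lem:van} it vanishes when $s$ alternates and its last entry is opposite to the first entry of $\sigma$. So, when the last entry of $s$ has this sign,
\begin{equation}\label{eq:values}
\Lambda(0,\pm1)=\pm\alpha,\qquad\Lambda(0,1,-1)=\alpha,\qquad\Lambda(1,0,-1)=\alpha-\beta,\qquad\Lambda(0,0,-1)=-\beta.
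\end{equation}
Each ladder below is the sum of $\Lambda$ over the dissections of its part in front of $\mathbf t$, because the subtracted terms contribute nothing. For $\ell=0$ they vanish by Lemma~\ref{lem:van}. For $\ell=1$ that part will contain a $*$, and the subtracted terms add up to ladders with $\ell=0$, which vanish by Lemma~\ref{lem:star}.

\subsection{Relations in the first three arguments}
For a function $\varphi$ of two labels write $\varphi[p,q]=\varphi(p/q,q)$. Consider the hexagon $(0,y_0,e,y_1,y_2,\infty)$, with $y_0$ black, as the beginning of a ladder. For $e=0$ and $e=\infty$ its quadrangulations give
\[ R_0(\varphi)=\varphi[v_1,v_0],\qquad R_\infty(\varphi)=\varphi[r,v_0]-\varphi[r,v_1], \]
where $v_i=y_i/(y_i-y_2)$ and $r=y_0/(y_1-y_2)$. The triple $(v_1,v_0,r)$ is a generic solution of
\begin{equation}\label{eq:triple}
v_1+r/v_0=1+r.
\end{equation}
Call $\varphi$ \emph{balanced} if $R_0(\varphi)=R_\infty(\varphi)$.

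\begin{Lem}\label{lem:alpha}
For every tail, $\alpha(\,\cdot\,,\cdot\,,\tau)$ is balanced, and $\alpha[p,q]=-\alpha[q,p]$. If $\mathbf t$ begins with a black vertex, then
\begin{equation}\label{eq:cov}
\alpha[p,q;\tau(\mathbf t)]=(-1)^k\alpha\Big[\frac p{p-1},\frac q{q-1};\tau(\mathbf t^{-1})\Big].
\end{equation}
\begin{proof}
The first claim is $\lad{y_0,*,y_1,\mathbf t}=0$. The triple $(v_0^{-1},v_1^{-1},r^{-1})$ also solves \eqref{eq:triple}, so \eqref{eq:inv} gives $\alpha[v_0,v_1]=\alpha[r,v_1]-\alpha[r,v_0]=-\alpha[v_1,v_0]$. For black $y_2$ we have $\lad{y_0,\infty,y_1,\mathbf t}=\alpha[1-y_1/y_2,\,1-y_0/y_2;\tau(\mathbf t)]$. The two parts of Lemma~\ref{lem:star} now give \eqref{eq:cov}.
\end{proof}
\end{Lem}

\begin{Lem}\label{lem:beta}
For every tail, $\beta(u,\cdot\,,\cdot\,,\tau)$ is balanced.
\begin{proof}
Put $S(X,Y)=\alpha(u,X,Y,\tau)+\alpha(X,u,Y,\tau)$. Equation \eqref{eq:reroot} with $i=2$ gives
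\[ S(X,Y)+\beta(u,X,Y,\tau)=-\alpha(X,Y,u\shuffle\tau), \]
so $S+\beta$ is balanced.

Now let $y_0$ be white, and put $u=1-y_0/y_1$, $u'=1-y_0/y_2$ and $r'=(y_1-y_0)/y_2$. Adding the contributions of the two ears and the middle quadrangle by means of \eqref{eq:values}, we find
\begin{align*}
-\lad{y_0,y_1,0,y_2,\mathbf t}&=R_0(S-\beta)-\alpha[u,u'],\\
-\lad{y_0,y_1,\infty,y_2,\mathbf t}&=R_\infty(S-\beta)-\alpha[r',u']+\alpha[r',u].
\end{align*}
Here $R_e$ is formed with $y_1,y_2,y_3$, and the explicit terms $\alpha$ have the tail $(\rho x_3,\tau(\mathbf t))$. The inverses of $u,u',r'$ solve \eqref{eq:triple}, so these terms contribute equally to both lines. The left sides agree by Lemma~\ref{lem:star}. Hence $S-\beta$ is balanced too.
\end{proof}
\end{Lem}

\begin{Prop}\label{prop:alpha}
For every tail $\tau$ we have $\alpha(X,Y,Z,\tau)=0$.
\begin{proof}
Let $\mathbf t$ begin at a white $y_3$. Let $B(u)$ be the common value of $R_0$ and $R_\infty$ on $\beta(u,\cdot\,,\cdot\,,\tau(\mathbf t))$, formed with $y_0,y_2,y_3$. It does not depend on $y_1$. Put $w=x_1x_2$.

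\emph{Two stars.} Expand $\lad{y_0,e,y_1,e',y_2,\mathbf t}$ according to the first letter of each word. This letter is the label of one of
\[ (0,y_0,e,y_1),\quad(y_0,e,y_1,e'),\quad(e,y_1,e',y_2),\quad(y_1,e',y_2,y_3). \]
By Lemma~\ref{lem:beta} the first contribution is independent of $e'$, and the last is independent of $e$. The middle two occur only for $e\ne e'$. They have labels $x_1^{\pm1}$ and $x_2^{\pm1}$ and opposite signs. Since $\lad{y_0,*,y_1,*,y_2,\mathbf t}=0$, we obtain
\begin{equation}\label{eq:B}
B(u)+B(1/u)=B(w/u)+B(u/w).
\end{equation}

\emph{A repeated vertex.} Next consider $\lad{y_0,e,y_0,y_1,y_2,\mathbf t}$. If a diagonal separates $n$ changes of colour from the string, the count \eqref{eq:count} now gives $m'\le m+1-n/2$. Also, no piece can consist of constants and $y_0$ alone. So only two kinds of dissection matter.

If a diagonal ends at $e$, it cuts off $(e,y_0,y_1,y_2)$ and leaves an ordinary ladder. The label of this quadrangle is $u=x_1(1-x_2)/(x_1-1)$ for $e=\infty$, and $u/w$ for $e=0$. If no diagonal ends at $e$, then $e=0$, and the preceding string vertex forms a zigzag $(0,y_0,0,y_0)$. The count then forces all cells to be steps. Hence
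\begin{equation}\label{eq:Z}
\lad{y_0,*,y_0,y_1,y_2,\mathbf t}=-\alpha[p,q;\tau_2]+B(u/w)-B(u),
\end{equation}
where $q=\rho^{-1}(x_2)$, $p=q\rho(x_1)$ and $\tau_2=\tau(y_2,\mathbf t)=(\rho x_3,\tau(\mathbf t))$.

Exchanging $x_1$ and $x_2$ sends $u$ to $w/u$, so by \eqref{eq:B} it preserves $B(u/w)-B(u)$. By Lemma~\ref{lem:star}, the left side of \eqref{eq:Z} is multiplied by $(-1)^k$ when the $y_i$ and $\mathbf t$ are inverted. Compare \eqref{eq:Z} with its inverted version and use \eqref{eq:cov}. It follows that
\[ E(x_1,x_2)=\alpha[p,q;\tau_2]-\alpha\Big[\frac{p-q}{p-1},q;\tau_2\Big] \]
is symmetric in $x_1,x_2$. On the other hand, $x_1\mapsto(x_1x_2)^{-1}$ exchanges the two terms of $E$. These substitutions are two transpositions of $x_1$, $x_2$, $(x_1x_2)^{-1}$. They cannot act on a non-zero function by opposite signs, so $E=0$.

\emph{Conclusion.} Regard $\alpha[p,q]$, for tails $(Z,\tau)$, as a function of the five points $0,\infty,1,p,q$. We have shown that it is invariant under $(0\,q)(1\,\infty)$. By \eqref{eq:inv} it is invariant under $(\infty\,q)(1\,0)$, and by Lemma~\ref{lem:alpha} it changes sign under $(p\,q)$. It is thus invariant under two different Klein four-groups, and hence under $A_5$.

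Now replace $(v_1,v_0,r)$ by $(r/v_0,r/v_1,r)$, which is again a solution of \eqref{eq:triple}. Since $\alpha[r,v]=\alpha[r,r/v]$, this negates $R_\infty(\alpha)$. But the map
\[ y\mapsto\frac{(1-v_1)(y-v_0)}{(1-v_0)(y-v_1)} \]
takes the even permutation $(v_0,v_1,1,\infty,0)$ of $(0,\infty,1,v_1,v_0)$ to $(0,\infty,1,r/v_0,r/v_1)$. So $R_0(\alpha)$ is unchanged. As $\alpha$ is balanced, it vanishes.
\end{proof}
\end{Prop}

\subsection{Proof of Theorem~\ref{thm:onetwo}}
Let $j=1$. For $m\ge3$, Proposition~\ref{prop:alpha} says that $f(x;s)$ is independent of $s_1$, so it vanishes. For $m=2$ we have $\gamma_1=\gamma_2$ by Lemma~\ref{lem:van} and $\gamma_1=-\gamma_2$ by \eqref{eq:sing}. Lemma~\ref{lem:sing} covers $m=1$, and also the case $j=2$, $m\le2$.

Let $j=2$ and $m\ge3$. Write $f_{ab}$ for the coefficient of $s_as_b$. By Proposition~\ref{prop:alpha}, $f_{1b}=0$ for $b\ge5$. Put $M=f_{14}$ and $L=f_{13}-f_{14}$. For $m=3$, read $M=0$ and ignore the fourth letter below.

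By Lemma~\ref{lem:van}, $f(x;s)$ vanishes at $(1,-1,1,\dots)$, at $(0,-1,1,\dots)$ and at $(1,0,-1,1,\dots)$. This gives
\begin{gather}
f_{11}=f_{12}-f_{13}+f_{14},\label{eq:c1}\\
f_{22}-f_{12}+\sum_{b>2}(-1)^bf_{2b}=-2L.\label{eq:c2}
\end{gather}
The coefficient of $s_1$ in \eqref{eq:sing} for $r=2$ gives $3f_{11}+f_{12}+f_{13}+f_{14}=0$. With \eqref{eq:c1} this yields $f_{12}=(L-M)/2$.

We indicate the order of the first four labels by digits, the other labels being fixed. In \eqref{eq:c2} move the second letter to the front by \eqref{eq:reroot}, and substitute \eqref{eq:c1}. Everything cancels except
\begin{equation}\label{eq:c3}
L(1234)+L(2134)+L(2314)=0.
\end{equation}
Comparing this with its image under $1\leftrightarrow3$ shows that $L(1234)=L(3214)$. Applying \eqref{eq:reroot} to $f_{14}$, $f_{13}$ and $f_{12}$, with $i=4,3,2$ respectively, gives
\begin{align*}
M(1234)&=-M(4321),\\
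f_{13}(1234)&=f_{13}(3214)+M(3241)+M(3421),\\
f_{12}(1234)&=-f_{12}(2134)-f_{13}(2314)-M(2341).
\end{align*}
The first two equations imply $M(123\shuffle4)=0$. The third, with \eqref{eq:c3}, then becomes
\[ L(2314)=-3\big(M(2314)+M(2341)\big). \]
So $L$ is symmetric in its first, third and fourth letters, and we may write $L(abcd)=L_b$. By \eqref{eq:c3} any three of the $L_b$ add up to zero. Hence $L=0$. (For $m=3$ this is immediate from the last display.) It follows that $M$ is antisymmetric in its last two letters, and hence in its first two.

Consequently $\alpha(X,Y,\tau)=-\alpha(Y,X,\tau)$ for every tail. In other words, $\alpha[p,q]$ changes sign when $q$ is moved by the involution $(0\,\infty)(1\,p)$. By \eqref{eq:cov} the same holds for $(0\,1)(\infty\,p)$, and by \eqref{eq:inv} for $(\infty\,1)(0\,p)$. The product of these three involutions is the identity, so $M=0$. Thus all $f_{1b}$ vanish, and so does $f(x;s)$. \qed

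\section{The remaining terms in weight at most 16}\label{sec:three}
\begin{Thm}\label{thm:three}
If $k\le8$, then $N_3=0$.
\begin{proof}
Let $j\ge3$, so that $m\le5$. We show that $f(x;s)$ vanishes modulo $N_{j+1}$. After applying a linear functional we may assume that the $G_c$ have rational coefficients.

Let $\kf$ be the common kernel of the $D_r$ in the free Lie algebra on the $a_i^{(e)}$. By Proposition~\ref{prop:add}, the differential of the leading Poincar\'e--Birkhoff--Witt symbol of $G_c$ is killed by every $D_r\otimes1$. So this symbol lies in $\operatorname{Sym}(\kf)$. Subtracting an element of $U(\kf)$ with the same symbol and repeating, we get $G_c\in U(\kf)$.

By the Shirshov--Witt theorem \cite{Re}, $U(\kf)$ is a free associative algebra. We choose Lie generators that are homogeneous in the degree and in each index $i$. By Lemma~\ref{lem:sing}, the generators with one letter are the $a_i^{(0)}$. We call these \emph{plain} and write them as $a_i$. The other generators have positive degree, and those with two letters have degree $1$. A generator $y$ with $n$ letters and degree $e$ satisfies $\bar y=(-1)^{n-1+e}y$. So the relation $\sum G_c\cdot a_c=0$ splits according to the set of non-plain generators involved.

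A monomial $y_1\cdots y_q$ with no plain letter cannot occur in $G_c$, since its coefficient is that of $y_1\cdots y_qa_c$ in the relation. Because $j\ge3$ and $m\le5$, every monomial that does occur consists of plain letters and a single generator $y$, with $n\ge3$ letters and degree $j$. This disposes of $m\le3$ and leaves
\[ (m,j,n)=(4,3,3),\quad(5,3,3),\quad(4,4,3),\quad(5,3,4). \]

In the last two cases $\bar y=y$, and $y$ omits two indices $b,c$. Let $\lambda$ be the coefficient of $a_by$ in $G_c$, and $\lambda'$ that of $a_cy$ in $G_b$. Let $\mu$ be the sum of the coefficients of $ya_b$ in $G_c$ and of $ya_c$ in $G_b$. The words $a_bya_c$, $ya_ca_b$ and $ya_ba_c$ in the relation give
\[ \lambda+\lambda'=\lambda+\mu=\lambda'+\mu=0. \]
Hence $\lambda=0$, and such a generator never stands last.

Thus either $f(x;s)$ is independent of $s_m$, or $j=3$ and, by Lemma~\ref{lem:sing},
\[ f(x;s)=C\,(s_{m-2}-s_{m-1})(s_{m-2}-s_m)(s_{m-1}-s_m)+h(s_1,\dots,s_{m-1}). \]
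In the latter case Lemma~\ref{lem:van} says that $\partial f/\partial s_m$ vanishes at $(1,-1,1,\dots)$, which forces $C=0$. So $f(x;s)$ is always independent of $s_m$, and it vanishes.
\end{proof}
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cobracket kills $N_1$, because $\Li_2(1)=0$ in $\Lc_2(F)$. By Theorem~\ref{thm:five} and the shuffle relations, $\Li_2(x_1)\otimes\dots\otimes\Li_2(x_k)\mapsto\pm f(x)$ defines an inverse to the induced map $\Qc/N_1\to\CoLie_k(\Lc_2(F))$. So the kernel is $N_1$. Now apply Theorems~\ref{thm:onetwo} and~\ref{thm:three}.
\end{proof}

\begin{Cor}
Let $2\le k\le8$. A linear combination of multiple polylogarithms of weight $2k$ has depth less than $k$, modulo products, if and only if its $(k-1)$-fold iterated truncated cobracket vanishes. In particular, $\Li_{k;1,\dots,1}$ satisfies the six-fold symmetries and the five-term relation in each argument modulo products and lower depth.
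\end{Cor}

\begin{Rem}
For $k\ge9$, Theorem~\ref{thm:main} shows that the conjecture in weight $2k$ and depth $k$ is equivalent to $N_3=0$, a statement about functions of $k-3$ variables. We have not proved this statement.
\end{Rem}

\begin{thebibliography}{CGR}
\bibitem[Ch]{Ch} S.~Charlton, \emph{Symmetries of weight 6 multiple polylogarithms and Goncharov's Depth Conjecture}, arXiv:2405.13853.
\bibitem[CGR]{CGR} S.~Charlton, H.~Gangl and D.~Radchenko, \emph{Functional equations of polygonal type for multiple polylogarithms in weights 5, 6 and 7}, arXiv:2012.09840.
\bibitem[Ga]{Ga} H.~Gangl, \emph{Multiple polylogarithms in weight 4}, arXiv:1609.05557.
\bibitem[Ge]{Ge} M.~Gerstenhaber, \emph{The cohomology structure of an associative ring}, Ann.\ of Math.\ \textbf{78} (1963), 267--288.
\bibitem[Go]{Go} A.~B.~Goncharov, \emph{Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.
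\bibitem[GR]{GR} A.~B.~Goncharov and D.~Rudenko, \emph{Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\bibitem[MR]{MR} A.~Matveiakin and D.~Rudenko, \emph{Cluster polylogarithms I: Quadrangular polylogarithms}, arXiv:2208.01564.
\bibitem[Re]{Re} C.~Reutenauer, \emph{Free Lie Algebras}, Oxford University Press, 1993.
\bibitem[Ru]{Ru} D.~Rudenko, \emph{On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J.~Amer.\ Math.\ Soc.\ \textbf{36} (2023); arXiv:2012.05599.
\bibitem[SW]{SW} D.~Sinha and B.~Walter, \emph{Lie coalgebras and rational homotopy theory, I: Graph coalgebras}, arXiv:math/0610437.
\end{thebibliography}

\end{document}
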